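# Two-bridge knots freely generate a retract of the equivariant concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all equivariant concordance relations among strongly invertible two-bridge knots: the mirror image of such a knot is its inverse, and there are no others. The resulting free group of infinite rank is a retract of Sakuma's equivariant concordance group. Hence every countable group is a quotient of that group. The same holds for the cobordism group of theta-curves and for the concordance groups of string links with at least two strings.

## 1. Introduction

A *directed strongly invertible knot* is a knot $K\subset S^3$ with a strong inversion $\rho$ and an oriented half-axis $h$, up to orientation-preserving equivalence. Modulo equivariant concordance, these knots form Sakuma's group $\widetilde{\mathcal C}$ [Sak]. The inverse of a knot is its mirror image with $h$ reversed. We allow arbitrary smooth involutions of $S^3\times I$ in a concordance.

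**Previous results.** Di Prisa and Framba proved that every two-bridge knot has infinite order in $\widetilde{\mathcal C}$ [DF1]. Many homomorphisms from $\widetilde{\mathcal C}$ to abelian groups are known [Sak, BI, AB, MP, D2]. Di Prisa proved that $\widetilde{\mathcal C}$ is not abelian [D1]. Di Prisa and Framba then proved that it is not solvable, using Milnor invariants and Brown's theorem on mixed Tate motives [DF2].

Alfieri and Boyle conjectured that $\widetilde{\mathcal C}$ contains a nonabelian free group ([AB]; see [DF2, §1]). The free Lie algebra used in [DF2] can be made to yield inexplicit free subgroups, but it says nothing about two-bridge knots or free quotients. To my knowledge, neither the equivariant concordance classification of two-bridge knots nor any nonabelian free quotient of $\widetilde{\mathcal C}$ was known.

**New results.** Consider all nontrivial two-bridge knots, with all their strong inversions and directions. Let $\mathcal B$ contain one from each mirror pair. Let $\Gamma$ be the image of the Artin representation of theta-curves (§4), which records their Milnor invariants. There is a natural homomorphism $\widetilde{\mathcal C}\to\Gamma$.

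**Theorem.** *The set $\mathcal B$ maps bijectively to a free basis of a free factor of $\Gamma$. Consequently $\mathcal B$ freely generates a subgroup $F(\mathcal B)\cong F_\infty$ of $\widetilde{\mathcal C}$, and there is a retraction $\widetilde{\mathcal C}\to F(\mathcal B)$. The inverse of a knot in $\mathcal B$ is its mirror image.*

**Corollary.**

1. *Directed two-bridge knots are equivariantly concordant only if they are equivalent. An equivariant connected sum of them is equivariantly slice if and only if it can be reduced to the empty sum by cancelling adjacent mirror pairs.*
2. *The set $\mathcal B$ is a basis of a $\mathbb Z^\infty$ summand of the abelianization of $\widetilde{\mathcal C}$.*
3. *The following groups surject onto $F_\infty$, and hence onto every countable group: $\widetilde{\mathcal C}$; its subgroup of knots that are slice in the ordinary sense; the theta-curve cobordism group $\Theta$; and the string link concordance groups $\mathcal C(n)$ for $n\ge2$.*

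In particular, any two distinct members of $\mathcal B$ verify the Alfieri–Boyle conjecture.

**Method.** We take the logarithm of a noncommutative Magnus representation and sum its coefficients over conjugacy classes. This gives a cocycle on $\Gamma$. We show that $\Gamma$ acts freely on the relevant conjugacy classes, and that the cocycle has finite support on each orbit. The almost stability theorem of Dicks and Dunwoody then splits $\Gamma$. Each two-bridge knot contributes a distinguished conjugacy class with coefficient $\pm1$, and $SL_2$ traces separate these classes.

The construction draws on the Artin representation [HL], Magnus representations and torsions of homology cylinders [Sa, CFK], noncommutative zeta functions [P], and Voiculescu's cyclic calculus [V].

## 2. Automorphisms of the completed free group

Let $L=\bigoplus L_n$ be the free Lie algebra over $\mathbb Q$ on $X,Y$. Let $\hat L\subset\hat U=\mathbb Q\langle\langle X,Y\rangle\rangle$ be its completion, and put $G=\exp\hat L$.

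For $g\ne1$, the *leading term* $\bar g$ is the lowest nonzero component of $\log g$, and its degree is the *depth* of $g$. Let $G_n$ be the subgroup of elements of depth at least $n$. Nonproportional homogeneous Lie elements do not commute, so the centralizer of $g\neq1$ is $g^{\mathbb Q}$.

Since $L_{n+1}=[L_n,X]+[L_n,Y]$, successive approximation gives conjugates $x$ of $e^X$ and $y$ of $e^Y$ with $xy=e^{X+Y}$. Put $z=(xy)^{-1}$. The group $F=\langle x,y\rangle$ is free, and $G$ is its Malcev completion.

Let $\mathcal A$ be the group of continuous automorphisms of $\hat L$ whose action on $G$ preserves each of the conjugacy classes $[x],[y],[z]$. These automorphisms preserve leading terms. Put $\mathcal O=\mathcal A/\operatorname{Inn}G$.

After composition with an inner automorphism, a non-inner $\phi\in\mathcal A$ has the *normal form*
$$\phi X=X,\qquad \phi Y=Y+[m,Y]+\text{higher terms},\qquad 0\ne m\in L_n,\quad n\ge2 .$$
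To see this, first arrange $\phi X=X$. Then remove the degree-one part of the conjugator of $Y$, using $e^{\mathbb QX}$ on the left and $e^{\mathbb QY}$ on the right. An automorphism in normal form is not inner, and its positive powers are again in normal form. Thus $\mathcal O$ is torsion-free.

Let $D$ be the derivation with $DX=0$ and $DY=[m,Y]$. Then
$$\phi[c]=[c]\ \Longrightarrow\ D\bar c\in[L_n,\bar c].\tag{1}$$
Indeed, write $\phi(c)=gcg^{-1}$. Multiplying $g$ by an element of $c^{\mathbb Q}$, we may assume that $g=1$ or $[\bar g,\bar c]\ne0$. Now compare lowest terms in $\phi(\log c)-\log c$.

### Free orbits

Call $c$ *rigid* if $[c]$ has trivial stabilizer in $\mathcal O$.

**Lemma 1.** *An element $c\ne1$ is rigid in each of the following cases.*

- (a) *It has depth $1$, and $\bar c$ is not a multiple of $X$, $Y$ or $X+Y$.*
- (b) *It has depth at least $2$.*
- (c) *It equals $asas^{-1}$, where $a$ is conjugate to $x^{\pm1}$ and $\bar s\in L_1\setminus\mathbb QX$.*

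*Proof.* Suppose that $\phi$ is in normal form and fixes $[c]$.

(a) Put $W_1=X+Y$ and $W_2=\bar c$. By (1), there are $m_i\in L_n$ with $[Y,m]=[W_i,m_i]$. Hence the tensors
$$f_i=Ym-W_im_i=mY-m_iW_i$$
are invariant under cyclic rotation. Regard them as multilinear forms on $L_1^*$. Take the basis $\beta_1,\beta_2$ of $L_1^*$ with $\beta_i(Y)=1$ and $\beta_i(W_i)=0$. Then $f_1(\beta_1,\cdot)=m=f_2(\beta_2,\cdot)$. For strings of arguments $u,v$ we obtain
$$f_1(\beta_1,u,\beta_2,v)=f_2(\beta_2,u,\beta_2,v)=f_2(\beta_2,v,\beta_2,u)=f_1(\beta_1,v,\beta_2,u)=f_1(\beta_2,u,\beta_1,v).$$
So $f_1$ is a symmetric tensor, and therefore so is $m$. A symmetric Lie element of degree at least $2$ is zero, a contradiction.

(b) Order words of equal length lexicographically with $X>Y$. The largest word $\hat e$ of a nonzero homogeneous Lie element $e$ exceeds all its proper rotations [R]. In degree at least $2$ it therefore begins with $X$ and ends with $Y$. Distinct words of this kind do not commute.

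Write $\hat c=X^kYv$, with $k\ge1$, for the largest word of $\bar c$. The largest word of $DY$ is $\hat mY$, which begins with $X$. So the largest word of $D\bar c$ arises only by substituting for the first $Y$ of $\hat c$. It is $X^k\hat mYv$, which begins with $X^{k+1}$ and ends with $YYv$.

By (1), $D\bar c=[e,\bar c]$. Subtracting a multiple of $\bar c$ from $e$, we may assume $\hat e\ne\hat c$. The largest word of $[e,\bar c]$ is then $\hat c\hat e$ or $\hat e\hat c$. The first begins with $X^kY$ and the second ends with $XYv$, a contradiction.

(c) We may assume $a=e^X$. Conjugating $c$ by $s^{-1/2}$ gives $\log c=2X+c_3+\cdots$. Modulo $[L,X]$, the term $c_3\in L_3$ is a nonzero multiple of $[Y,[Y,X]]$. The argument for (1) gives $Dc_3\in[L,X]$. With $v=DY$ we have
$$D[Y,[Y,X]]=2[v,[Y,X]]+[[Y,v],X],$$
so $[v,[Y,X]]=[e,X]$ for some $e\in L_{n+2}$. Now order words with $Y>X$. Then $\hat v$ begins with $YY$, so the largest word on the left is $\hat vYX$. The largest word on the right ends with $XX$, a contradiction. ∎

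### Two invariants of orbits

Substitute generic traceless $2\times2$ matrices for $X$ and $Y$. This represents $G$ in $SL_2$ over a power series ring. Write $\operatorname{tr}$ for the character.

The trace of any word in traceless $2\times 2$ matrices $X,Y$ is a universal polynomial in $\operatorname{tr}X^2$, $\operatorname{tr}Y^2$ and $\operatorname{tr}(X+Y)^2$. Hence $\operatorname{tr}$ is $\mathcal A$-invariant. The elements
$$A=\operatorname{tr}x,\qquad B=\operatorname{tr}y,\qquad C=\operatorname{tr}z$$
are algebraically independent, because their quadratic terms are. Put $E_0=\mathbb Q(A,B,C)$.

For the second invariant, let $\tau(w)$ count the noncrossing pairings of the letters of a word $w$ that join only equal letters. Extend $\tau$ linearly. This is the free semicircular trace: the vacuum state on full Fock space, where each letter acts by creation plus annihilation. Thus $\tau(P^*P)>0$ for a nonzero real polynomial $P$, where $*$ reverses words. A homogeneous Lie element satisfies $W^*=\pm W$, so
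$$\tau(W^2)\ne0\qquad\text{for }0\ne W\in L_j\otimes\mathbb R.\tag{2}$$
For $P\in\hat U$, let $\tau_N(P)$ be the value of $\tau$ on its degree-$N$ component.

**Lemma 2.** *Each $\tau_N$ is $\mathcal A$-invariant.*

*Proof.* Inner automorphisms preserve $\tau_N$, since $\tau$ is a trace. Let $\phi$ be in normal form. We first show that $\tau\circ D=0$.

By (1), subtracting an inner derivation from $D$ gives a derivation $D'$ with $D'X=[X,u]$, $D'Y=[Y,v]$ and $D'(X+Y)=0$. The tensor $f=Xu+Yv$ is then cyclically invariant. On words define
$$\partial w=\sum_{w=w'Xw''}w'\otimes w'',\qquad \nabla w=\sum_{w=w'Xw''}w''w'.$$
Then $u=\nabla f/(n+1)$. For every polynomial $P$, the tensor $\partial\nabla P$ is invariant under exchange of its two factors. Sorting pairings by the partner of the first letter gives $\tau(XP)=(\tau\otimes\tau)(\partial P)$.

The letters $X$ of $P$ therefore contribute to $\tau(D'P)$ the amount
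$$\tau([X,u]\nabla P)=\tau(X[u,\nabla P])=(\tau\otimes\tau)\big(\partial[u,\nabla P]\big).$$
Expand by the Leibniz rule. The terms involving $\partial u=\sum u'\otimes u''$ sum to
$$\sum\big(\tau(u')\tau(u''\nabla P)-\tau((\nabla P)u')\tau(u'')\big)=0,$$
by the symmetry of $\partial u$. The terms involving $\partial\nabla P$ cancel in the same way. The same argument applies to the letters $Y$. Hence $\tau\circ D=0$.

For each of $X$, $Y$ and $X+Y$, the derivation $D$ differs by an inner derivation from one that kills that element. So $\exp D\in\mathcal A$, by the Baker–Campbell–Hausdorff formula. Now $\phi\exp(-D)$ is the identity or is in normal form with larger $n$. Repeat until $n\ge N$, when invariance is clear. ∎

### Finiteness

Choose a total order on each $\mathbb Q$-vector space $L_n$, and declare $g>1$ when $\bar g>0$. This is a bi-invariant, $\mathcal A$-invariant order on $G$. From now on, *order* means one of these.

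For a finite set $T$ of positive elements, let $T^*$ be the set of words in $T$. Higman's lemma [H] says that every subset of $T^*$ has finitely many minimal elements for the subsequence order. Inserting letters increases the value of a word in $G$. Hence the values form a well-ordered set, and each value comes from finitely many words. This holds in any bi-ordered group.

**Lemma 3.** *For $g\in G$ and $c\ne1$, only finitely many words $w\in T^*$ satisfy $gw\in\mathcal Ac$.*

*Proof.* Let $d$ be the depth of $c$. All elements of $\mathcal Ac$ have the same image in the ordered group $G/G_{d+1}$. So there are finitely many possibilities for the subsequence of $w$ formed by its letters of depth at most $d$.

Move these letters to the left and absorb them in $g$. This conjugates the other letters by finitely many possible elements. We may therefore assume that $\bar g=\bar c$ and that all letters of $T$ have depth greater than $d$.

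Suppose there are infinitely many solutions $w$. Let $k_j$ be the number of letters of depth $j$ in $w$, and put $\lambda=\max_jk_j^{1/(j-d)}$. Then $\lambda\to\infty$ along a sequence of solutions.

Expand the degree-$n$ component of $\log(gw)$ in the components of $g-1$ and of $t-1$, as $t$ runs through the letters of $w$. A factor of depth $j$ can be chosen in at most $\lambda^{j-d}$ ways. So products of $r$ factors contribute $O(\lambda^{n-rd})$, and single factors of depth less than $n$ contribute $O(\lambda^{n-d-1})$. For $n>d$ this gives
$$(\log gw)_n=\sum_{t\text{ a letter of depth }n}\bar t+O(\lambda^{n-d-1}).$$

Along a subsequence, each $\lambda^{d-n}(\log gw)_n$ converges to some $W_n\in L_n\otimes\mathbb R$, and $W_n=0$ for large $n$. The convex hull of finitely many positive rational vectors misses $0$. Hence $W_n\neq0$ for some $n>d$.

Let $j>d$ be largest with $W_j\ne0$. By (2),
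$$\lambda^{2d-2j}\,\tau_{2j}\big((\log gw)^2\big)\longrightarrow\tau(W_j^2)\ne0 .$$
But $\tau_{2j}((\log gw)^2)$ is constant by Lemma 2. This is a contradiction. ∎

## 3. A logarithm indexed by conjugacy classes

Fix an order. Let $\mathcal R$ be the ring of Malcev–Neumann series $\sum f_gg$, with $f_g\in\mathbb Q$, whose support lies in some set $gT^*$. It contains $\mathbb QG$, and $\mathcal A$ acts on it.

The ring $\mathcal R$ is a division ring. A nonzero element is uniquely $rg_0(1-u)$, with $r\in\mathbb Q^\times$, $g_0\in G$, and $u$ supported on the positive elements of some $gT^*$. The words $w$ with $gw>1$ have finitely many minimal elements $w_0$. Every such $gw$ is some $gw_0$ times a product of conjugates of letters by suffixes of $w_0$. So $u$ is supported on nonempty words in a finite positive set, and $\sum u^k\in\mathcal R$.

By Lemma 3, the formal sum of conjugacy classes $\operatorname{Tr}f=\sum_{g\ne1}f_g[g]$ is defined, and it has finite support on each $\mathcal A$-orbit. The same lemma justifies the rearrangement $\operatorname{Tr}(ff')=\operatorname{Tr}(f'f)$. Define
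$$\zeta\big(rg_0(1-u)\big)=-\sum_{k\ge1}\frac{\operatorname{Tr}(u^k)}{k}.$$
Again only finitely many terms contribute on each orbit.

The map $\zeta$ is an $\mathcal A$-equivariant homomorphism on $\mathcal R^\times$. Indeed, each homogeneous part of
$$\log((1-u)(1-v))-\log(1-u)-\log(1-v)$$
is a sum of commutators, and only finitely many parts contribute to any class. Note that
$$\zeta(1-t)=\zeta(1-t^{-1})=-\sum_{j\ge1}[t^j]/j\qquad(t>1).\tag{3}$$

We will also use the following *face rule*. Let $\chi:G\to\mathbb Q$ be a homomorphism, and let $H$ be a subgroup on which $\chi(g)>0$ implies $g>1$. For $0\ne f\in\mathbb QH$, let $f_{\min}$ be the sum of its terms with least $\chi$. Then the part of $\zeta(f)$ supported on $\ker\chi$ is $\zeta(f_{\min})$. This holds because $f=f_{\min}(1-u)$ with $u$ supported where $\chi>0$.

**Lemma 4.** *Let $M$ be a square matrix over $\mathbb QG$.*

- (a) *If $M$ is invertible over $\hat U$, then it is invertible over $\mathcal R$.*
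- (b) *If $M$ annihilates a column over $\hat U$ with an entry $1$, then it is singular over $\mathcal R$.*

*Proof.* Consider finite sums of series supported on sets $gT^*$ with $T\cap G_n=\emptyset$. They form a subring, which maps homomorphically to the analogous division ring $\mathcal R_n$ of $G/G_n$. These subrings exhaust $\mathcal R$.

The Ore domain $S_n=\mathbb Q[G/G_n]$ has its division ring of fractions inside $\mathcal R_n$. It also embeds in the completed enveloping algebra $\hat U_n$ of $L/L_{\ge n}$, since distinct group-like elements are linearly independent.

(a) If $M$ is singular over $\mathcal R$, it annihilates a column with an entry $1$. It is therefore singular over some $\mathcal R_n$, and so annihilates a nonzero column over $S_n$. This contradicts invertibility over $\hat U_n$.

(b) If $M$ is invertible over $\mathcal R$, it is invertible over some $\mathcal R_n$. Clearing denominators gives $M'M=sI$ over $S_n$, with $s\neq0$. Applying this to the given column yields $s=0$ in $\hat U_n$, a contradiction. ∎

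## 4. Cocycles from theta-curves

A *theta-curve* $\theta\subset S^3$ has ordered vertices $v_0,v_1$, joined by three edges labelled $x,y,z$. Its exterior has $H_1=\mathbb Z^2$ and $H_2=0$. Let $\pi$ be its group.

The thrice-punctured spheres around the vertices give homomorphisms $i_0,i_1:F\to\pi$. Each is well defined up to conjugation and sends $x,y,z$ to oriented meridians.

Stallings' theorem [St] says that a homomorphism of finitely generated groups which is bijective on $H_1(-;\mathbb Q)$ and onto on $H_2(-;\mathbb Q)$ induces an isomorphism of Malcev completions. So there is a unique $\alpha:\pi\to G$ such that $\alpha i_0$ is the inclusion, and $\alpha i_1$ extends to an automorphism $\phi\in\mathcal A$. Its class in $\mathcal O$ is the *Artin class* of $\theta$.

For a vertex sum $\theta\theta'$, the group is $\pi*_F\pi'$, mapped to $G$ by $\alpha$ and $\phi\alpha'$. Hence Artin classes multiply. Mirroring and exchanging the vertices inverts the class. So the Artin classes form a subgroup $\Gamma\subset\mathcal O$, which is torsion-free.

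A directed knot $(K,\rho,h)$ gives a theta-curve in $S^3/\rho$. Its edge $x$ is $K/\rho$, its edge $y$ is $h$, and its edge $z$ is the other half-axis. The orientation of $h$ orders the vertices. This theta-curve determines the directed knot, and equivariant sums become vertex sums.

By transfer, the quotient of an equivariant concordance is a rational homology cobordism containing a copy of $\theta\times I$. By duality, its exterior is a rational homology cobordism between the two theta-curve exteriors. In it, the maps $i_k$ from the two ends agree up to conjugation. Stallings' theorem shows that the two Artin classes agree. We obtain a homomorphism $\widetilde{\mathcal C}\to\Gamma$, and likewise a surjection $\Theta\to\Gamma$.

### The Magnus scalar

Consider cocycles $\kappa:\pi\to\mathcal R$, so that $\kappa(gg')=\kappa(g)+\alpha(g)\kappa(g')$.

The exterior has a two-dimensional spine of Euler characteristic $-1$. Thus $\pi$ has a presentation with generators $i_0x,i_0y,g_1,\dots,g_n$ and $n$ relators $r_i$. The Fox matrix $M=(\alpha(\partial r_i/\partial g_j))$ has invertible augmentation, so it is invertible over $\hat U$. By Lemma 4(a), cocycles correspond bijectively to their values on $i_0x$ and $i_0y$. The same is true for $i_1$.

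*Every cocycle factors through $\alpha(\pi)$.* To see this, suppose $\alpha(g)=1$, and choose the presentation with $g_1=g$. The equation
$$u-1=\partial_x(u)(x-1)+\partial_y(u)(y-1)$$
defines cocycles $\partial_x,\partial_y:G\to\hat U$. Replace the first column of $M$ by the Fox derivatives with respect to $i_0x$. The resulting matrix annihilates the column $(1,\partial_x\alpha g_2,\dots,\partial_x\alpha g_n)$.

By Lemma 4(b), some nonzero $\mathcal R$-valued cocycle vanishes on $g$ and $i_0y$. Likewise one vanishes on $g$ and $i_0x$. These two span the right vector space of cocycles, which proves the claim.

A cocycle defines an affine action $g\cdot v=\alpha(g)v+\kappa(g)$ on $\mathcal R$. If $\alpha(g)\ne1$, then $g$ has a unique fixed point $o(g)$. Put
$$d_k=o(i_ky)-o(i_kx)\qquad(k=0,1).$$
Both are right-linear functionals of $\kappa$ whose kernel is the line of coboundaries. Hence $d_1=\mu_\theta d_0$ for a unique $\mu_\theta\in\mathcal R^\times$. This series is supported on $\alpha(\pi)$, since the series with that support form a division subring.

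Conjugating $i_0$ or $i_1$ does not change $\zeta(\mu_\theta)$. Using the pair $(z,x)$ in place of $(x,y)$ does not change it either, because at both vertices
$$y(1-z)\big(o(x)-o(z)\big)=(1-y)\big(o(y)-o(x)\big).$$

**Proposition 5.** *Fix an order and an element $c\ne1$. The part of $\zeta(\mu_\theta)$ supported on the orbit $\Gamma[c]$ depends only on the Artin class of $\theta$. It defines a cocycle*
$$\delta_c:\Gamma\to\mathbb Q\big[\Gamma[c]\big].$$
*This cocycle vanishes on $\theta$ unless $\operatorname{tr}c\in\operatorname{tr}\alpha(\pi)$. If $c$ is rigid, the target is a free $\mathbb Q\Gamma$-module with basis $[c]$.*

*Proof.* Restricting cocycles to the two halves of a vertex sum gives $\mu_{\theta\theta'}=\phi(\mu_{\theta'})\mu_\theta$. Hence
$$\zeta(\mu_{\theta\theta'})=\zeta(\mu_\theta)+\phi\,\zeta(\mu_{\theta'}).$$

Suppose that $\phi$ is inner. Conjugate $i_1$ in $\pi$ so that $i_1x=i_0x$. Then $\phi$ is conjugation by $x^r$ for some $r\in\mathbb Q$. Write $i_1y=\ell(i_0y)\ell^{-1}$ with $\ell\in\pi$. Then $\alpha(\ell)\in x^ry^{\mathbb Q}$, and abelianizing shows that $r\in\mathbb Z$.

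After a further conjugation in $\pi$, we therefore have $\alpha i_1=\alpha i_0$. Cocycles factor through $\alpha(\pi)$, so $\mu_\theta=1$.

Now let $\theta$ and $\theta'$ have the same Artin class. Multiply both on the left by a theta-curve of the inverse class. The displayed formula then gives $\zeta(\mu_\theta)=\zeta(\mu_{\theta'})$. The remaining assertions follow from Lemma 3, the support of $\mu_\theta$, and the invariance of $\operatorname{tr}$. ∎

### From cocycles to free factors

We use the **almost stability theorem** [DD, III.8.5]. Let $S$ be a $\Gamma$-set with finite stabilizers. Let $V$ be a $\Gamma$-stable equivalence class of functions $S\to\mathbb Q$, where functions are equivalent if they differ at finitely many points. Then $V$ is the vertex set of a $\Gamma$-tree with finite edge stabilizers.

**Lemma 6.** *Let $\delta:\Gamma\to\mathcal M$ be a cocycle into a free $\mathbb Q\Gamma$-module. Suppose that the elements $\delta(\gamma_i)$, $i\in I$, form a basis of $\mathcal M$. Then the $\gamma_i$ freely generate a free factor $H$ of $\Gamma$.*

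*Proof.* Let $N$ be the kernel of $F(I)\to\Gamma$. Applying $\delta$ to an element of $N$ shows that all its Fox derivatives vanish in $\mathbb Q\Gamma$. By Magnus' theorem, it lies in $[N,N]$. So the free group $N$ is perfect, and hence trivial.

Define a module map $\sigma:\mathcal M\to\mathbb Q\Gamma$ by $\sigma\delta(\gamma_i)=\gamma_i-1$. The cocycle
$$\eta(\gamma)=\gamma-1-\sigma\delta(\gamma)$$
vanishes on $H$. Projecting to $\mathbb Q[\Gamma/H]$ shows that it vanishes nowhere else.

The module of all functions $\Gamma\to\mathbb Q$ is coinduced, so $\eta(\gamma)=\gamma v-v$ for some function $v$. Apply the almost stability theorem to $v+\mathbb Q\Gamma$. The edge stabilizers are trivial, since $\Gamma$ is torsion-free. The vertex $v$ has stabilizer $H$, so $H$ is a free factor by Bass–Serre theory. ∎

## 5. Curves on a rational tangle

Model the boundary of a trivial two-string tangle by $\mathbb R^2$ modulo the half-turns about points of $\mathbb Z^2$. The punctures $P_{ij}$ are indexed by $(i,j)$ modulo $2$. The strings are parallel to the vertical segments $P_{00}P_{01}$ and $P_{10}P_{11}$. Integer translations, the shear $(i,j)\mapsto(i,i+j)$, and the reflection $(i,j)\mapsto(i,-j)$ all extend over the tangle.

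The tangle group is free on meridians $a,b$ dual to the bridge discs. Suppose a path crosses the $i$-th vertical line from left to right at ordinate $r$. It reads $a^\epsilon$ for $i$ even and $b^\epsilon$ for $i$ odd, where $\epsilon=(-1)^{\lfloor r\rfloor}$. Clockwise loops about $P_{00},P_{10},P_{01},P_{11}$ read $a,b,a^{-1},b^{-1}$. Translation by $(0,1)$ changes words by the automorphism $\iota:a\mapsto a^{-1},\ b\mapsto b^{-1}$.

An arc between punctures of slope $q/p$, with $p\ge1$, reads a word $w$ of length $p-1$ that alternates between $a^{\pm1}$ and $b^{\pm1}$. The simple closed curve of that slope reads a cyclically alternating word of length $2p$. Let $w_i$ be the prefix of $w$ of length $i$, and set
$$J(w)=\sum_{i=0}^{p-1}(-1)^iw_i .$$
Suppose the arc runs from the string of $e$ to the string of $e'$, where $e,e'\in\{a,b\}$. In an affine action, telescoping gives
$$w\cdot o(e')-o(e)=\pm J(w)\big(o(b)-o(a)\big),\tag{4}$$
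with the plus sign when $e=a$.

For the next lemma, assume that the free group $\langle a,b\rangle$ lies in $G$, and that $\chi:G\to\mathbb Q$ satisfies $\chi(a)=\chi(b)=1$. Assume that the order makes the face rule apply to $\langle a,b\rangle$. Write $\zeta_0$ for the part of $\zeta$ on $\ker\chi$.

**Lemma 7.**

- (a) *If $u,u'$ are read by the two arcs of a slope $q_0/p_0$ with $q_0$ odd, then $\zeta_0J(u)=\zeta_0J(u')$.*
- (b) *Let $p,q$ be coprime, with $q$ even and $0<q<p$. Let $w$ be read by the segment from $(0,0)$ to $(p,q)$. There is a cyclically alternating word $c\in\ker\chi$, of length strictly between $0$ and $p$, such that the part of $\zeta_0J(\iota w)-\zeta_0J(w)$ on $\Gamma[c]$ is $\pm[c]$.*

*Proof.* (a) Reversing an arc multiplies $J$ on the left by a signed group element. So orient the arc of $u$ to start at an even ordinate. The closed curve around it reads $t=e\,u\,e'^{-1}u^{-1}$, with $e,e'\in\{a,b\}$. Thus $\chi(t)=0$.

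Consider the axis of $t$ in the Cayley tree. Its vertices fall into consecutive *blocks* of size $p_0$, alternately of the forms $t^j\{u_i\}$ and $t^je\{u_i\}$. On the axis, $\chi$ attains its minimum only in blocks of the first kind, and its maximum only in blocks of the second kind.

The extremal vertices therefore occur in alternating *runs* of minima and maxima, one run in each block. These runs depend only on the axis. Up to sign and left translation, $J(u)_{\min}$ is the sum $\Sigma$ of one run of minima. The same closed curve surrounds the other arc, so the same is true of $J(u')_{\min}$. Apply the face rule.

(b) Choose $0<p_0<p/2$ and $q_0$ with $qp_0-pq_0=\pm1$. Then $q_0$ is odd. For $0<i<p$,
$$\Big\lfloor \frac{iq}{p}\Big\rfloor=\Big\lfloor\frac{iq_0\pm i/p}{p_0}\Big\rfloor=\Big\lfloor\frac{iq_0\pm1/2}{p_0}\Big\rfloor .$$
Thus $w_0,\dots,w_{p-1}$ are consecutive vertices on the axis of a word $t$ read by the closed curve of slope $q_0/p_0$. They start at the beginning of a block and include at least two whole blocks.

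Since $q$ is even, the $i$-th and $(p-i)$-th exponents of $w$ are opposite. Hence $\chi(w_{p-1-i})=\chi(w_i)$. The last run that is met therefore has the same type and size as the first. So all runs that are met are complete, and their number is odd, say $2k+1$. Here $k\ge1$ and $2kp_0<p$.

Translation by $(0,1)$ preserves slopes, so $\iota(t)$ is conjugate to $t^{\pm1}$. Thus $\iota$ carries the axis to a translate of itself, exchanging maxima and minima. Up to signs and left translations, we obtain
$$J(w)_{\min}=(1+t+\dots+t^{k_+-1})\Sigma,\qquad J(\iota w)_{\min}=(1+t+\dots+t^{k_--1})\Sigma,$$
where $\{k_+,k_-\}=\{k,k+1\}$. Therefore
$$\zeta_0J(\iota w)-\zeta_0J(w)=\pm\big(\zeta(1-t^{k+1})-\zeta(1-t^k)\big).$$
Invert $t$ if necessary so that $t>1$, and put $c=t^k$. Distinct powers of $t$ have distinct leading terms, so they lie in distinct orbits. The claim follows from (3). ∎

**Lemma 8.** *Let a cyclically alternating word have length $2n$, with $2r$ cyclic sign changes among its exponents. Write its $SL_2$ trace as $\Phi(S,T,Z)$, where $S=\operatorname{tr}a$, $T=\operatorname{tr}b$ and $Z=\operatorname{tr}ab$. Then $\Phi$ has degree $n$ in $Z$, with leading coefficient $\pm1$. Moreover,*
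$$\tilde\Phi(\xi)=(ST)^{-n}\Phi(S,T,ST\xi)$$
*lies in $\mathbb Z[S^{-1},T^{-1}][\xi]$, and it specializes to $\pm\xi^{n-r}(1-\xi)^r$ at $S^{-1}=T^{-1}=0$.*

*Proof.* Replace inverses by adjugates and allow arbitrary matrices $a,b$. The trace is an integer polynomial in $S,T,Z,\det a,\det b$, homogeneous of degree $n$ in each matrix. This gives the degree bounds and the assertion about coefficients.

The specialization is obtained by setting both determinants to zero. Take $a/S$ and $b/T$ to be orthogonal projections onto lines at angle $\vartheta$. Their adjugates are the complementary projections. Then $\xi=\cos^2\vartheta$, and the trace is $\pm(ST)^n\cos^{2n-2r}\vartheta\,\sin^{2r}\vartheta$. ∎

## 6. Two-bridge knots

We use the classification of strong inversions [Sak, Proposition 3.6; HHS, §2]. Up to equivalence, a strong inversion of a nontrivial two-bridge knot preserves a bridge sphere and is of one of two kinds.

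- A *standard* inversion acts on both trivial tangles by half-turns. It preserves each string of the first tangle and exchanges the strings of the second.
- An *exceptional* inversion exchanges the tangles, and its axis lies in the bridge sphere. This kind is needed only for certain hyperbolic knots.

We will see in both cases that reversing $h$ gives an equivalent directed knot. Thus mirroring is inversion, and we may choose the orientation of $S^3$ freely.

For each $K\in\mathcal B$ we construct a rigid element $c_K$ and a cocycle $\delta_K:\Gamma\to\mathbb Q[\Gamma[c_K]]$ such that
$$\delta_K(K)=\pm[c_K].\tag{5}$$
Put $E_K=E_0(\operatorname{tr}c_K)$. Let $v_B=-\deg_B$ and $v_C=-\deg_C$ be the valuations at infinity on $E_0$, extended to an algebraic closure.

### Standard inversions

The quotient of the first ball contains an unknotted H-shaped tree, whose middle edge is a half-axis. The quotient of the second ball contains a trivial tangle, to which we apply §5.

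The graph is determined by the slope $q/p$ of the boundary of the disc dual to the middle edge. Since the graph is a nontrivial theta-curve, $p$ is odd and $p\ge3$. By shears and reflection, assume that $q$ is even and $0<q<p$.

Translation by $(0,1)$ exchanges the vertices and preserves each edge. Translation by $(1,0)$ fixes the vertices and exchanges the two edges other than the middle one. So reversing $h$ does not change $K$. Up to mirror image, $K$ is determined by $p$, $q$, and the label $y$ or $z$ of the middle edge.

The group $\pi=\langle a,b\rangle$ is free, so $\alpha$ is injective. If the middle edge is $z$, then
$$i_0(x,y)=(a,\,wbw^{-1}),\qquad i_1(x,y)=(a,\,\iota(w)b\,\iota(w)^{-1}),$$
with $w$ as in Lemma 7(b). If the middle edge is $y$, the same formulas hold for the pair $(z,x)$. By (4),
$$\zeta(\mu_K)=\zeta J(\iota w)-\zeta J(w).$$

Choose an order refining $\chi$. Let $c_K$ be the word from Lemma 7(b), and put $\delta_K=\delta_{c_K}$. The values of $\chi$ on the three meridians are $1,1,-2$, while $\chi(c_K)=0$. So $c_K$ is rigid by Lemma 1(a) or (b), and (5) holds.

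**Lemma 9.** *For standard $K$, the field $E_K$ contains the traces of all elements of $\pi$. It has degree $p$ over $E_0$, has no intermediate fields, and is totally ramified at $v_B$ or at $v_C$. Distinct standard members of $\mathcal B$ have distinct fields.*

*Proof.* Suppose the middle edge is $z$; the other case is symmetric. Put $\Bbbk=\mathbb Q(A,B)$. All traces lie in $\Bbbk(Z)$, and $C=\Phi(A,B,Z)$ is the trace of $awbw^{-1}$. Lemma 8 applies with $n=p$ and $r=q$. So $\Bbbk(Z)/E_0$ has degree $p$ and is totally ramified at $v_C$.

By Lüroth's theorem, an intermediate field would give a decomposition $\pm\tilde\Phi=f\circ g$ into monic polynomials of degree at least $2$, with $g(0)=0$. The top coefficients of $\tilde\Phi$ determine $g$ recursively, with division only by $\deg f$. Division with remainder then determines $f$. So both polynomials have coefficients in $\mathbb Q[A^{-1},B^{-1}]$.

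Specializing gives a decomposition of $\pm\xi^{p-q}(1-\xi)^q$. If the outer factor has one distinct root, its degree divides $\gcd(p,q)=1$. If it has two, the inner factor is totally ramified over two finite points, and so is linear. Both are impossible, so there is no intermediate field.

The trace of $c_K$ has degree strictly between $0$ and $p$ in $Z$. It is therefore not in $E_0$, and $E_K=\Bbbk(Z)$.

This field is not totally ramified at $v_B$. Otherwise the minimal polynomial $\tilde\Phi(\xi)-C/(AB)^p$ would reduce at $B^{-1}=0$ to $\pm(\xi-\xi_0)^p$, with $\xi_0\in\mathbb Q[A^{-1}]$. Setting $A^{-1}=0$ would contradict Lemma 8. So $E_K$ determines the label of the middle edge, as well as $p$.

Finally, suppose that $\Bbbk(Z)=\Bbbk(Z')$ for parameters $q$ and $q'$. The function $C$ has a unique pole, so $Z'$ is an affine function of $Z$. Hence the two polynomials $\tilde\Phi$ have the same critical values. After specialization, the only nonzero critical value is $\pm q^q(p-q)^{p-q}/p^p$. This determines $\{q,p-q\}$, and parity then gives $q=q'$. ∎

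### Exceptional inversions

Now the quotient is one trivial tangle, with its boundary folded by a reflection. The reflection fixes two punctures, which lie on different strings because $K$ is connected. We may assume that it fixes $P_{00},P_{11}$ and exchanges $P_{10},P_{01}$.

Choose an invariant quadrilateral $P_{00}P_{10}P_{11}P_{01}$. Its sides at $P_{00}$ lift to a basis $f=(p,q)$, $f'=(p',q')$ of $\mathbb Z^2$, with $q$ and $p'$ even. Normalize so that $0\le q<p$ and $p'\ge0$.

The two diagonals from $P_{10}$ to $P_{01}$ have directions $f\pm f'$, and each crosses one half-axis. Let $p_y$ and $p_z$ be the denominators of the slopes of the diagonals crossing the edges $y$ and $z$. Thus
$$\{p_y,p_z\}=\{p+p',|p-p'|\}.$$
These numbers are odd and coprime. Both are at least $3$. Otherwise the vertical slope and its reflection would have a common Farey neighbour, and $K$ would be a torus knot or trivial.

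The ordered pair $(p_y,p_z)$ determines $p$, $p'$ and the edge labels. It determines $(q,q')$ up to even shears and reflection. Translation by $(1,1)$ exchanges the vertices and preserves each edge. So reversing $h$ does not change $K$, and $(p_y,p_z)$ determines $K$ up to mirror image.

The exterior is obtained from the tangle exterior by gluing two annuli. Hence
$$\pi=\langle a,b,s\mid b=sas^{-1}\rangle$$
is free on $a,s$, and it embeds in $G$. Define homomorphisms $\psi,\chi:G\to\mathbb Q$ by $\psi(a)=\chi(s)=0$ and $\psi(s)=\chi(a)=1$. Since $a$ is a meridian of the edge $x$, the homomorphism $\psi$ is independent of $K$ up to sign.

Let $w,w',w''$ be read by the sides $P_{00}P_{10}$, $P_{00}P_{01}$ and $P_{11}P_{10}$. The fourth side $P_{01}P_{11}$ reads $\iota w$. From either vertex, go along a side to $P_{10}$, pass through the glued annuli, and return along the other side. This gives loops
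$$g_0\in ws\langle a\rangle w'^{-1},\qquad g_1\in w''s\langle a\rangle\,\iota(w).$$
Up to multiplication on either side by powers of $i_kx$, the loop $g_k$ is $(i_ky)^{\pm1}$. Put $d=o(b)-o(a)$. By (4),
$$g_0\cdot o(a)-o(a)=\big(J(w)-g_0J(w')\big)d,$$
$$g_1\cdot o(b)-o(b)=\big(g_1\iota(w)^{-1}J(\iota w)-J(w'')\big)d .$$
Up to group elements, the left sides are $(1-(i_ky)^{\pm1})d_k$. These two prefactors have the same value of $\zeta$.

Use the two orders that are lexicographic in $(\psi,\chi)$ and in $(-\psi,\chi)$ on $L_1$. Since $\psi(g_k)=1$, the face rule shows that the part of $\zeta(\mu_K)$ on $\ker\psi$ is, respectively,
$$\zeta J(w'')-\zeta J(w)\qquad\text{and}\qquad\zeta J(\iota w)-\zeta J(w').\tag{6}$$
Choose the two orders to agree on $\ker\psi$.

*Suppose $p\ge3$.* Take $c_K$ from Lemma 7(b). It lies in $\ker\psi\cap\ker\chi=G_2$, so it is rigid. Let $\delta_K$ be the sum of the cocycles $\delta_{c_K}$ for the two orders. By Lemma 7(a), the contributions of $w'$ and $w''$ cancel. So (5) holds.

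*Suppose $p=1$.* Then $w=1$, $q'=\pm1$, and $p'=2j$ with $j\geq2$. Up to applying $\iota$,
$$J(w')=(1+ba+\dots+(ba)^{j-1})(1-b).$$
Put $c_K=ab$, which is rigid by Lemma 1(c). Let $\delta_K=\delta_{c_K}$ for the second order. By (3), the class $[ab]$ has coefficient $-1$ in (6). The only other class there with the same leading term is $[b^2]$. It has a different trace, because $\operatorname{tr}ab$ is transcendental over $\mathbb Q(A)$, as we check below. So (5) holds again.

In both cases, Lemma 8 shows that $\operatorname{tr}c_K$ is a nonconstant polynomial in $Z=\operatorname{tr}ab$ over $\mathbb Q(A)$.

**Lemma 10.** *For exceptional $K$, let $f\in\mathbb Q(A)[Z]$ have degree $m>0$. Then $f$ is algebraic over $E_0$, of degree greater than $\max(p_y,p_z)$. Exactly $p_y$ of its conjugates have negative $v_B$, and these have $v_B=-2m/p_y$. Exactly $p_z$ have negative $v_C$, and these have $v_C=-2m/p_z$.*

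*Proof.* The traces $A,B,C$ are polynomials in $\operatorname{tr}a,\operatorname{tr}s,\operatorname{tr}as$, so the latter are algebraically independent. Hence $Z=A^2-\operatorname{tr}[a,s]$ is transcendental over $\mathbb Q(A)$.

Take coherently oriented meridians $n,v,e$ of the three consecutive corners of the quadrilateral, with $v$ at $P_{00}$. Choose them so that $nve$ is the inverse of the fourth meridian. All four meridians have trace $A$.

The curves $nv$ and $ve$ have the slopes of the sides. The curves $ne$ and $nvev^{-1}$ have the slopes of the diagonals. Up to inversion, the half-axes have meridians $g$ and $g'=vg$, where $gng^{-1}=e^{-1}$. The statement is symmetric in the two labels, so assume $B=\operatorname{tr}g$ and $C=\operatorname{tr}g'$.

Diagonalize $n$, and put
$$u_y=g_{11}g_{22},\qquad u_z=g'_{11}g'_{22},\qquad u=g_{11}g'_{22}+g_{22}g'_{11}.$$
Expanding $(g'_{11}B-g_{11}C)(g'_{22}B-g_{22}C)$ gives
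$$u_zB^2-uBC+u_yC^2=4u_yu_z-u^2.\tag{7}$$
The diagonal part of a matrix $M$ is $\frac12M+(2n-A)M(2n-A)/(2A^2-8)$. Apply this to $g^{-1}$ and $g'^{-1}$, multiply by $g$ or $g'$, and take traces. Using $\operatorname{tr}(nve)=A$, we get
$$\begin{aligned}(A^2-4)u_y&=A^2-2-\operatorname{tr}(ne),\\ (A^2-4)u_z&=A^2-2-\operatorname{tr}(nvev^{-1}),\\ (A^2-4)u&=A\big(\operatorname{tr}(nv)+\operatorname{tr}(ve)-4\big).\end{aligned}$$
By Lemma 8, the right sides have degrees $p_y$, $p_z$ and $(p_y+p_z)/2$ in $Z$. Their leading coefficients are $\pm1$, $\pm1$ and $\pm A$. So the right side of (7) has degree $p_y+p_z$.

Equation (7) is thus a nondegenerate conic in $B,C$ over $\mathbb Q(A,Z)$. By Gauss' lemma, dividing it by $\gcd(u_y,u_z,u)\in\mathbb Q(A)[Z]$ gives the minimal polynomial of $Z$ over $E_0$.

Neither of $u_y,u_z$ divides the other. To see this, set $A=0$, so that $a^{-1}=-a$ and $b^{-1}=-b$, and write $Z=\omega+\omega^{-1}$. The equations $u_y=0$ and $u_z=0$ become $\omega^{p_y}=\epsilon_y$ and $\omega^{p_z}=\epsilon_z$, for fixed signs. Divisibility would force one of $p_y,p_z$ to divide the other.

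So the greatest common divisor has degree less than $\min(p_y,p_z)$, and $[E_0(Z):E_0]>\max(p_y,p_z)$.

At $v_C$, the Newton polygon of (7) has a single rising edge, from $(p_y,-2)$ to $(p_y+p_z,0)$. Hence exactly $p_z$ roots have negative valuation, namely $-2/p_z$. None of these is a root of the divisor that was removed. The same holds at $v_B$, with $p_y$ in place of $p_z$.

Evaluate $f$ at all the conjugates of $Z$. Exactly $p_z$ of the values have negative $v_C$, and exactly $p_y$ have negative $v_B$, with the valuations stated. Each value is repeated $[E_0(Z):E_0(f)]$ times. This index therefore divides $\gcd(p_y,p_z)=1$, which proves the lemma. ∎

## 7. Proofs of the main results

*Proof of the Theorem.* We first show that
$$\delta=(\delta_K)_{K\in\mathcal B}:\Gamma\longrightarrow\mathcal M=\bigoplus_{K\in\mathcal B}\mathbb Q\big[\Gamma[c_K]\big]$$
takes values in the direct sum.

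For any theta-curve, the matrix entries of $\alpha(\pi)$ generate a finitely generated field containing $E_0$. The elements of that field which are algebraic over $E_0$ have bounded degree. By Lemmas 9 and 10, only finitely many $K\in\mathcal B$ have $[E_K:E_0]$ below a given bound. By Proposition 5, only finitely many $\delta_K$ are nonzero on the given theta-curve.

Since every $c_K$ is rigid, $\mathcal M$ is free with basis $\{[c_K]\}$. Now let $K\ne K'$ be in $\mathcal B$. We claim that $\delta_K(K')=0$ in each of the following three cases.

- *Both knots are standard.* By Lemma 9, $E_K\not\subset E_{K'}$. So $\operatorname{tr}c_K$ is not a trace in the group of the theta-curve of $K'$.
- *$K$ is exceptional and $K'$ is standard.* By Lemma 10, the conjugates of $\operatorname{tr}c_K$ have unequal valuations at $v_B$, and also at $v_C$. The field $E_{K'}$ is totally ramified at one of these valuations. So $\operatorname{tr}c_K\notin E_{K'}$.
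- *Both knots are exceptional.* The orbit of $c_K$ lies in $\ker\psi$, and the orders defining $\delta_K$ refine $\pm\psi$. Suppose $\delta_K(K')\ne0$. By (6), the orbit meets the subgroup $\langle a,b\rangle$ belonging to $K'$. Then $\operatorname{tr}c_K$ is a nonconstant polynomial in the coordinate $Z$ of $K'$. Applying Lemma 10 to both knots gives $p_y/p_z=p'_y/p'_z$. By coprimality the pairs agree, so $K=K'$, a contradiction.

Together with (5), this shows that $\delta(K')=\pm[c_{K'}]$ when $K'$ is standard. When $K'$ is exceptional, $\delta(K')$ is $\pm[c_{K'}]$ plus a finite $\mathbb Q\Gamma$-combination of standard basis elements. Hence the elements $\delta(K')$ form a basis of $\mathcal M$.

By Lemma 6, the images of the members of $\mathcal B$ freely generate a free factor $H$ of $\Gamma$. The composite
$$\widetilde{\mathcal C}\to\Gamma\to H\cong F(\mathcal B)$$
is the required retraction. The assertion about mirror images was established in §6. ∎

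*Proof of the Corollary.* Part 1 is the normal form theorem for free groups. Part 2 follows by abelianizing the retraction.

For part 3, we have surjections $\mathcal C(n)\to\mathcal C(2)\to\Theta\to\Gamma\to F_\infty$. The first forgets strings, and the second is de Campos' map (see [DF2, §4]). Finally, the subgroup of ordinarily slice knots contains $[\widetilde{\mathcal C},\widetilde{\mathcal C}]$. Its image is therefore a nontrivial normal subgroup of $F_\infty$, which is free of infinite rank. ∎
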